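\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ex}[theo]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\wt}{wt}
\def\bbZ{\mathbb{Z}}
\def\bbP{\mathbb{P}}
\def\MM{\mathcal{M}}
\def\HH{\mathcal{H}}

\title{Birational automorphism groups of\\ toric noncommutative spaces and of the Weyl plane}
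\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove noncommutative versions of the Noether--Castelnuovo theorem. The automorphism groups of the skew field of the quantum plane, away from roots of unity, and of the first Weyl skew field are generated by inner and elementary automorphisms. In higher dimensions we determine which quantum tori have, up to inner ones, only monomial birational automorphisms. This answers a question of Artamonov and Cohn and proves a conjecture of Artamonov.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and summary}
Quantum tori are the basic toric noncommutative spaces. Their function algebras have invertible generators $x_1,\dots,x_n$ with relations $x_ix_j=q_{ij}\,x_jx_i$. Their skew fields of fractions, together with those of the Weyl algebras, take the place of rational function fields in noncommutative geometry. The automorphism groups of these skew fields are therefore the noncommutative Cremona groups.

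Automorphisms of a quantum torus itself are monomial, and those of the first Weyl algebra were found by Dixmier \cite{Dix}. In commutative birational geometry, the Noether--Castelnuovo theorem gives generators of the plane Cremona group, and Blanc \cite{Bla} found generators of the subgroup preserving $dx\wedge dy/xy$. Much less is known about skew fields. Alev and Dumas \cite{AD} and Artamonov and Cohn \cite{AC} studied the quantum plane through Laurent series. It is shown in \cite{AC} that every automorphism is, up to elementary ones, conjugation by such a series. This left the question whether the elementary and inner automorphisms generate the whole group. Fryer \cite{Fry} showed that the conjugating series need not be rational and that non-surjective endomorphisms exist. For $n\geq3$ and independent parameters $q_{ij}$, Artamonov conjectured that inner and monomial automorphisms suffice; see \cite{Art} for his results on this case. Birational maps of noncommutative surfaces are constructed in \cite{PV,Rai}, but these constructions do not describe an arbitrary automorphism of the skew field. As far as we know, generators were not known in any of these cases, nor for the Weyl skew field.

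In this paper we solve these problems. Let $k$ be algebraically closed. If $yx=qxy$ and $q$ is not a root of unity, we show that the automorphism group of the skew field is generated by the inner automorphisms and the maps
\begin{equation}\label{eqn:qgen}
(x,y)\longmapsto\big(x,\,f(x)\,y\big)~,\qquad (x,y)\longmapsto\big(f(y)\,x,\,y\big)~,
\end{equation}
where $f$ is a nonzero rational function (Theorem \ref{theo:q}). If $yx-xy=1$ and $k$ has characteristic zero, it is generated by the inner automorphisms and the maps
\begin{equation}\label{eqn:wgen}
(x,y)\longmapsto(y,-x)~,\qquad (x,y)\longmapsto\big(r(x),\,r'(x)^{-1}y+f(x)\big)~,
\end{equation}
where $r$ is a M\"obius transformation and $f\in k(x)$ (Theorem \ref{theo:weyl}). For quantum tori of any dimension $n\geq 2$ over any field, we give a necessary and sufficient condition for every birational automorphism to be monomial up to an inner one (Corollary \ref{cor:rigid}). Artamonov's conjecture is a special case (Corollary \ref{cor:art}).

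Our method has a parallel in the idea of Barnes, Schenkel and Szabo \cite{BSS} that maps of toric noncommutative spaces should be probed by noncommutative test algebras. In their work such test algebras, or stages, reveal tangent vectors of the automorphism group which ordinary points miss, namely the braided derivations \cite[Theorem 8.2]{BSS}. We work without their equivariance condition and without their topos. Our stages are square-zero extensions by bimodules built from the generic level curve of a coordinate function. We show that every tangent vector at such a stage fixes that coordinate, up to an inner derivation. The behaviour of the level curve at infinity supplies one such tangent vector. Comparing these facts gives a noncommutative form of Noether's inequality, from which the degree of an automorphism can be lowered.

Several ideas are borrowed. Derivations with values in a tensor product are familiar from double Poisson geometry \cite{VdB}, and our treatment of infinity follows Tate \cite{Tat}. The reduction step for the Weyl plane adapts the algorithm of Katz and Arinkin \cite{Kat,Ari}, with the added requirement that all operations be independent of the level. Viewing an automorphism as a holonomic bimodule is advocated in \cite{BKK}, and the polyhedral arguments in higher dimensions are in the spirit of \cite{BG}. We do not determine the relations among the generators. Nor do we find generators in dimension $n\geq3$ when the condition of Corollary \ref{cor:rigid} fails.

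The paper is organized as follows. In Section \ref{sec:prelim} we attach a simple module to an automorphism of either plane. In Section \ref{sec:tangent} we study tangent vectors at noncommutative stages and deduce a lifting property of this module. Sections \ref{sec:q} and \ref{sec:weyl} treat the quantum plane and the Weyl plane. Section \ref{sec:higher} treats higher dimensions and can be read independently. Appendix \ref{app} proves the facts about completions that are used in Section \ref{sec:q}.

\section{\label{sec:prelim}Module preliminaries}
In Sections \ref{sec:prelim}--\ref{sec:weyl} the field $k$ is algebraically closed and $A$ is one of the algebras
\begin{align*}
&k\langle x^{\pm1},y^{\pm1}\rangle/(yx-qxy)~, && q\in k^\times\text{ not a root of unity} &&\text{(quantum plane)},\\
&k\langle x,y\rangle/(yx-xy-1)~, && \operatorname{char}k=0 &&\text{(Weyl plane)}.
\end{align*}
Let $F$ be the skew field of fractions of $A$, and $R\subset F$ the subring generated by $A$ and $k(x)$. Expansion in $k(x)((y^{-1}))$ shows that the centralizer of $x$ in $F$ is $k(x)$. Automorphisms are $k$-linear, and modules are right modules unless stated otherwise.

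For a field extension $K'$ of $k$ put $A_{K'}=K'\otimes A$. The ring $F_{K'}=K'\otimes F$ is its Ore localization at $A\setminus0$. Recall from \cite{MR} that $A_{K'}$ is a simple hereditary noetherian domain. It has no nonzero finite-dimensional modules, its torsion-free modules are flat, and its finitely generated torsion modules have finite length. The functor $U\mapsto U^\vee:=\Ext^1(U,A_{K'})$ is an exact duality between right and left modules of finite length. A projective resolution of $U$ of length one gives
\begin{equation}\label{eqn:exttor}
\Hom(U,Y)\simeq\Tor_1(Y,U^\vee)~,\qquad \Ext^1(U,Y)\simeq Y\otimes_{A_{K'}}U^\vee
\end{equation}
for every module $Y$.

The Hochschild homology and cohomology of an $A_{K'}$-bimodule are both computed by the Koszul complex of two commuting operators. These are $\mathrm{Ad}_x-1$, $\mathrm{Ad}_y-1$ for the quantum plane and $\mathrm{ad}_x$, $\mathrm{ad}_y$ for the Weyl plane. Hence, for a left module $E$ and a right module $Y$, there is a natural isomorphism
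\begin{equation}\label{eqn:pd}
H^1\big(A_{K'},E\otimes_{K'}Y\big)\simeq H_1\big(A_{K'},E\otimes_{K'}Y\big)\simeq\Tor_1(Y,E)~.
\end{equation}
The left-hand side is the space of derivations modulo inner derivations.

\begin{defi}
Let $G\subseteq\Aut(F)$ be generated by the inner automorphisms and the maps \eqref{eqn:qgen}, respectively \eqref{eqn:wgen}. A \emph{coordinate system} is the image of $(x,y)$ under an element of $G$.
\end{defi}

Applying \eqref{eqn:qgen} or \eqref{eqn:wgen} to a coordinate system gives another one. For the quantum plane, $G$ contains the scalings and the monomial maps given by $SL_2(\bbZ)$. In particular $(y,x^{-1})$ is a coordinate system. We shall write $(x,y)$, $A$ and $R$ for whichever coordinate system is in use and for the subrings which it defines.

Fix $\sigma\in\Aut(F)$ and put $\xi=\sigma(x)$ and $\eta=\sigma(y)$ in the original coordinates. Our task is to show that $(\xi,\eta)$ is a coordinate system. Let $K=k(\lambda)$, and let $Q_\xi$ be $F$ regarded as an $F_K$-module on which $\lambda$ acts as left multiplication by $\xi$. Thus
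\begin{equation}
Q_\xi\simeq F_K/(\xi-\lambda)F_K~.
\end{equation}
The module $V$ of the next lemma represents the generic level curve $\xi=\lambda$ in a given coordinate system.

\begin{lem}\label{lem:V}
$Q_\xi$ has a smallest nonzero $A_K$-submodule $V$. It has the following properties.
\begin{itemize}
\item[a)] $V\otimes_AF=Q_\xi$ and $\End(V)=K$. Both $V$ and $V^\vee$ are torsion-free over $A$.
\item[b)] The module $\MM:=V\otimes_{K[x]}K(x)$ depends only on the subrings $k(x)\subset R$ of $F$.
\end{itemize}
\end{lem}
\begin{proof}
Write $\xi=P_1P_2^{-1}$ with $P_i\in A$. Then $1\in Q_\xi$ is killed by $\lambda P_2-P_1$, so it generates a module of finite length. This contains a simple module $V$. Any two nonzero $A$-submodules of $F$ intersect nontrivially, so $V$ lies in every nonzero $A_K$-submodule.

Clearly $V\otimes_AF=Q_\xi$. An endomorphism of $V$ is therefore left multiplication by an element of the centralizer of $\xi$, which is $k(\xi)$. The module $V^\vee$ is simple and $F\otimes_AV^\vee\simeq F_K/F_K(\xi-\lambda)\neq0$, so $V^\vee$ has no $A$-torsion. Finally, $V\,k(x)$ is the smallest nonzero $K\otimes R$-submodule of $Q_\xi$, which gives b).
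\end{proof}

Let $a$ and $b$ be the ranks of $V$ over $K[x]$ and over $K[y]$. They are finite, and they are the two degrees of the level curve.

\begin{lem}\label{lem:end}
If $a=0$ in some coordinate system, then $\sigma\in G$.
\end{lem}
\begin{proof}
A nonzero $g\in V$ satisfies a nontrivial relation $\sum_i\xi^i\,g\,p_i(x)=0$. So the right $k(x)$-space $W=\sum_i\xi^ig\,k(x)$ is finite-dimensional, and $\xi W\subseteq W$. The degree in $y$ takes finitely many values on $W\setminus0$, hence $\xi$ has degree zero. The elements of $W$ of least degree form, with $0$, a line $g_0\,k(x)$, and this line is stable under $\xi$. After conjugating by $g_0$ we may assume that $\xi=r(x)\in k(x)$. The centralizer $k(\xi)$ of $\xi$ then contains $x$, so $r$ is a M\"obius transformation.

For the Weyl plane, $\eta-r'(x)^{-1}y$ commutes with $\xi$ and so lies in $k(x)$. For the quantum plane, $\eta$ normalizes $k(x)$, and expansion in $y$ gives $\eta=f(x)\,y^j$. Then $r(q^jx)=q\,r(x)$, which forces $j=\pm1$ and $r=c\,x^j$. In both cases $(\xi,\eta)$ is a coordinate system.
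\end{proof}

\section{\label{sec:tangent}Tangent vectors at noncommutative stages}
Consider the functor of points $B\mapsto\Hom(F_K,B)$ on all $K$-algebras. For a bimodule $N$ we evaluate it at the square-zero extension $B=F_K\oplus N$. As in \cite[Section 7]{BSS}, the points lying over the identity map are the derivations $F_K\to N$. We take $N=E\otimes_KQ_\xi$.

\begin{lem}\label{lem:tangent}
Let $E$ be a left $F_K$-module and $D:F_K\to E\otimes_KQ_\xi$ a derivation. Then $D(\xi)=\xi n-n\xi$ for some $n\in E\otimes_KQ_\xi$.
\end{lem}
\begin{proof}
Because $\sigma$ is an automorphism, we may transport the statement and assume that $\xi=x$. Then $R=\bigoplus_jk(x)\,y^j$ is an $A_K$-submodule of $Q_x$ with $R\otimes_AF=Q_x$. As $E$ is an $F_K$-module, the map $\Tor_1(R,E)\to\Tor_1(Q_x,E)$ is an isomorphism. By \eqref{eqn:pd} we can subtract an inner derivation so that $D(A_K)\subseteq\bigoplus_jE\otimes y^j$.

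The inner derivation defined by $e\otimes y^j$ sends $y$ to $ye\otimes y^j-e\otimes y^{j+1}$. Subtracting such derivations, we arrange that $D(y)\in E\otimes1$. Now apply $D$ to the defining relation of $A$. With $q=1$ for the Weyl plane, we get
\begin{equation}
y\,D(x)-q\,D(x)\,y=q\,x\,D(y)-D(y)\,x\ \in\ E\otimes1~.
\end{equation}
Suppose that $D(x)\neq0$ has lowest and highest degrees $j_0\leq j_1$. Then the left-hand side has nonzero components in the two distinct degrees $j_0$ and $j_1+1$, which is impossible. Hence $D(x)=0$.
\end{proof}

Tangent vectors of this kind produce extensions of modules. Let $E$ be a left and $Y$ a right module over an algebra, and let $E^*$ be the linear dual of $E$. A derivation $D$ with values in $E\otimes Y$ makes $X_D:=Y\oplus E^*$ into an extension of $E^*$ by $Y$, through
\begin{equation}\label{eqn:XD}
(v,\varphi)\,f:=\big(vf+(\varphi\otimes1)(Df),\ \varphi f\big)~.
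\end{equation}
Cohomologous derivations give isomorphic extensions.

\begin{lem}\label{lem:tate}
Let $X$ be a locally linearly compact vector space with a continuous module structure. Let $Y\subset X$ be a discrete submodule such that $X/Y\simeq E^*$ as topological modules. Then this extension is isomorphic to $X_D$ for some $D$.
\end{lem}
\begin{proof}
Choose an open linearly compact complement of $Y$ and identify it with $E^*$. The component $E^*\to Y$ of the action of $f$ is continuous and has discrete target. It is therefore given by an element $Df\in E\otimes Y$. Associativity of the action is the Leibniz rule for $D$.
\end{proof}

We next compare two independent level curves. Let $\Omega$ be an algebraic closure of $k(\lambda_1,\lambda_2)$. For $i=1,2$ let $V_i=V\otimes_K\Omega$, where $\lambda\mapsto\lambda_i$. An element of $\Omega$ which is algebraic over both $k(\lambda_1)$ and $k(\lambda_2)$ lies in $k$. The main result of this section is the following lifting property.

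\begin{propo}\label{propo:lift}
Let $D:A_\Omega\to V_1^\vee\otimes_\Omega V_1$ be a derivation. Every $A_\Omega$-module map $\varphi:V_2\to(V_1^\vee)^*$ lifts to $X_D$.
\end{propo}
\begin{proof}
Put $Q_i=V_i\otimes_AF=F_\Omega/(\xi-\lambda_i)F_\Omega$ and $E_i=F\otimes_AV_i^\vee$. By Lemma \ref{lem:V}, $V$ is flat over $A$ and $V^\vee$ embeds in $F\otimes_AV^\vee$. So $V\otimes_AV^\vee$ embeds in $V\otimes_AF\otimes_AV^\vee$. Since $\Omega$ is flat over $K\otimes K$, the map
\begin{equation}\label{eqn:inj}
V_i\otimes_{A_\Omega}V_j^\vee\longrightarrow Q_i\otimes_{A_\Omega}V_j^\vee=Q_i\otimes_{F_\Omega}E_j
\end{equation}
is injective for $i\neq j$.

The map $\varphi$ is a linear functional on $V_2\otimes_{A_\Omega}V_1^\vee$. By \eqref{eqn:inj} it extends to a functional on $Q_2\otimes_{F_\Omega}E_1$, that is, to an $F_\Omega$-module map $\tilde\varphi:Q_2\to E_1^*$. The derivation $D$ extends to the localization as $\tilde D:F_\Omega\to E_1\otimes_\Omega Q_1=E_1\otimes_KQ_\xi$.

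By Lemma \ref{lem:tangent} we have $\tilde D(\xi)=\xi n-n\xi$. The linear section $\psi\mapsto((\psi\otimes1)(n),\psi)$ of $X_{\tilde D}\to E_1^*$ then commutes with $\xi$. A map out of $Q_2$ is just an element killed by $\xi-\lambda_2$, so $\tilde\varphi$ lifts to $X_{\tilde D}$.

The obstruction to lifting $\varphi$ is the class in $\Ext^1(V_2,V_1)$ of the cocycle $(v,f)\mapsto(\varphi(v)\otimes1)(Df)$. Its image in $\Ext^1(V_2,Q_1)$ is the restriction of the obstruction for $\tilde\varphi$, and so it vanishes. The map between these two groups is injective by \eqref{eqn:exttor} and \eqref{eqn:inj}.
\end{proof}

\section{\label{sec:q}The quantum plane}
For a primitive vector $e=(e_1,e_2)\in\bbZ^2$, let $w_e$ be the valuation which assigns to a Laurent polynomial the minimum of $e_1i+e_2j$ over its monomials $x^iy^j$. Choose monomials $t,s$ with $w_e(t)=0$, $w_e(s)=1$ and $st=qts$. The completion of $A_{K'}$ at $w_e$ is $\widehat A_e=K'[t^{\pm1}]((s))$.

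For a finitely generated torsion $A_{K'}$-module $U$, put
\begin{equation}
\widehat U_e:=U\otimes_{A_{K'}}\widehat A_e~,\qquad L_e(U):=\dim_{K'((s))}\widehat U_e~,\qquad U_\infty:=\bigoplus_e\widehat U_e~.
\end{equation}
A \emph{lattice} $\Gamma_e\subset\widehat U_e$ is a finitely generated $K'[[s]]$-submodule which spans $\widehat U_e$ and is stable under $t^{\pm1}$. The direct sums $\Gamma=\bigoplus_e\Gamma_e$ are the lattices of $U_\infty$, and they define its topology. The following facts are proved in Appendix \ref{app}.

\begin{propo}\label{propo:inf}
The numbers $L_e(U)$ are finite, almost all of them vanish, and lattices exist.
\begin{itemize}
\item[a)] $U$ embeds in $U_\infty$. For every lattice $\Gamma$, the spaces $U\cap\Gamma$ and $U_\infty/(U+\Gamma)$ are finite-dimensional.
\item[b)] We have $\sum_eL_e(U)\,e=0$. Let $\Pi(U)$ be a convex polygon, possibly degenerate, whose edge with inner normal $e$ has lattice length $L_e(U)$. Its height and width are the ranks of $U$ over $K'[x]$ and $K'[y]$. For two such modules,
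\begin{equation}\label{eqn:euler}
\dim\Ext^1(U,U')-\dim\Hom(U,U')=-\sum_eL_e(U')\,\min_{\Pi(U)}e~.
\end{equation}
\item[c)] If $K'$ is algebraically closed, $\widehat U_e$ has a composition series with factors $\widehat A_e/(t-c)\widehat A_e$. Modulo $q^\bbZ$, the numbers $c$ are the eigenvalues of $t$ on $\Gamma_e/\Gamma_es$, for any lattice $\Gamma_e$.
\item[d)] If $K'$ is algebraically closed, then $U_\infty/U\simeq(U^\vee)^*$ as topological modules.
\end{itemize}
\end{propo}

We apply this to $V$ and write $L_e=L_e(V)$ and $\Pi=\Pi(V)$. Let $L_e^0$ be the number of eigenvalues of $t$ on $\Gamma_e/\Gamma_es$ which lie in $k$, counted with multiplicity. Put
\begin{equation}
\mu_e:=\max_{c\in k^\times}\ \dim_K\ker\big(t-c:\widehat V_e\to\widehat V_e\big)~.
\end{equation}
This plays the role of the largest multiplicity of a base point on the boundary component $e$.

For large $n$ the operator $t-c$ is bijective on $\Gamma_es^n$ and on $\widehat V_e/\Gamma_es^{-n}$. So the dimension of its kernel is unchanged by field extension. The fixed field of $s\mapsto qs$ in $K((s))$ is $K$, so a $K$-basis of this kernel is linearly independent over $K((s))$. In particular $\mu_e\leq L_e$.

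\begin{propo}[Noether inequality]\label{propo:noether}
We have $\displaystyle-\sum_eL_e\,\min_\Pi e\ \leq\ \sum_e\mu_e\,L_e^0$.
\end{propo}
\begin{proof}
By \eqref{eqn:exttor}, the space $\Hom(V_2,(V_1^\vee)^*)$ is dual to $\Ext^1(V_1,V_2)$. By \eqref{eqn:euler}, its dimension is at least the left-hand side. Proposition \ref{propo:inf} and Lemma \ref{lem:tate} show that $(V_1)_\infty$ is of the form $X_D$. By Proposition \ref{propo:lift}, the same lower bound therefore holds for the dimension of
\[
\Hom\big(V_2,(V_1)_\infty\big)=\bigoplus_e\Hom_{\widehat A_e}\big(\widehat V_{2,e},\widehat V_{1,e}\big)~.
\]
Each composition factor of $\widehat V_{2,e}$, with parameter $c$, contributes at most the dimension of the kernel of $t-c$ on $\widehat V_{1,e}$. If this kernel is nonzero, then $c$ is algebraic over both $k(\lambda_1)$ and $k(\lambda_2)$. So $c\in k$, and the contribution is at most $\mu_e$.
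\end{proof}

\begin{ex}
For $\xi=x+y$ we have $V=A_K/(x+y-\lambda)A_K$, and $\Pi$ is the unit triangle. The eigenvalue on the hypotenuse is constant, while those on the other two edges depend on $\lambda$. Both sides of the inequality equal $1$.
\end{ex}

There are always two edges with a non-constant eigenvalue. Let $w_+\neq w_-$ be the valuations of $F$ given by its embeddings in $k(\xi)((\eta))$ and $k(\xi)((\eta^{-1}))$.

\begin{lem}\label{lem:move}
In every coordinate system, $w_\pm=w_{e_\pm}$ for primitive vectors $e_\pm$ with $L^0_{e_\pm}<L_{e_\pm}$.
\end{lem}
\begin{proof}
Let $w=w_\pm$. Its residue field $k(\xi)$ is commutative, so $w(x)$ and $w(y)$ do not both vanish. Choose monomials $t,s$ with $w(t)=0<w(s)$ and $st=qts$. Conjugation by $s$ multiplies the residue of $t$ by $q$, so this residue is transcendental over $k$. Hence $w$ is a multiple of some $w_e$. As its value group is $\bbZ$, we have $w=w_e$.

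Take $0\neq g\in V$ and put $V^0=g\,K[t^{\pm1}][s]$. Its completion is a lattice. Since $w$ is trivial on $k(\xi)$, we have $w\geq w(g)$ on $V^0$. So $V^0/V^0s$ maps onto the one-dimensional $K$-space $\{w\geq w(g)\}/\{w>w(g)\}$. The scalar by which $t$ acts on this space is not in $k$, because $w(t-c)=0$ for all $c\in k$.
\end{proof}

We now estimate the effect of the maps \eqref{eqn:qgen} on the degrees. Call $e$ \emph{slanted} if $e_1e_2\neq0$. A slanted $e$ attains its minimum on the unit square at a single vertex. For each vertex $(i,j)$ put
\begin{equation}
\nu_{ij}:=\sum_eL_e\,\min(|e_1|,|e_2|)~,
\end{equation}
where the sum is over the slanted $e$ belonging to that vertex. Let $S=(0,1)$, $N=(0,-1)$, $W=(1,0)$ and $E=(-1,0)$ be the inner normals of the sides of the square. For a side $e$, let $m_e$ be the maximum of $\mu_e$ and of the numbers $\nu_{ij}$ at its two ends.

We consider two polynomials $v,v'$ in $x$, each of one of three types, with the following weights:
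\begin{equation}
\begin{array}{c|ccc} v& x-c& x& 1\\ \hline \wt(v)&\mu_S&\nu_{00}&\nu_{10}\end{array}
\qquad\qquad
\begin{array}{c|ccc} v'& x-c'& x& 1\\ \hline \wt(v')&\mu_N&\nu_{01}&\nu_{11}\end{array}
\end{equation}

\begin{lem}\label{lem:reduce}
Suppose that $a>0$. For each choice of types there are $c,c'\in k^\times$ such that the degrees $\tilde a,\tilde b$ in the coordinate system $(x,\tilde y)$, with $\tilde y=v^{-1}v'y$, satisfy
\begin{equation}
\tilde a=a~,\qquad \tilde b\leq a+b-\wt(v)-\wt(v')~.
\end{equation}
\end{lem}
\begin{proof}
The equality follows from Lemma \ref{lem:V} b). Let $\beta$ denote the asserted bound for $\tilde b$.

We first choose lattices. Take an eigenspace of $x$ in $\widehat V_S$ of dimension $\mu_S$, with eigenvalue $c\in k^\times$. Add a sufficiently small lattice to its $K[[s]]$-span. This gives a lattice $\Gamma_S$ such that the eigenspace embeds in $\Gamma_S/\Gamma_Ss$. So $x-c$ has a cokernel of dimension at least $\mu_S$ on this quotient. Multiplying $\Gamma_S$ by a negative power of $s$ preserves this property, if $c$ is changed by a power of $q$. Hence $\Gamma_S$ can be taken as large as we wish. Choose $\Gamma_N$ and $c'$ in the same way.

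Complete these to a lattice $\Gamma$ and put $u=v'y$. Then $\Gamma u+\Gamma v$ lies in the subspace $\Gamma'$ with components
\[
\Gamma'_S=\Gamma_Sy+\Gamma_Sv~,\qquad \Gamma'_N=\Gamma_N+\Gamma_Nv'y~,\qquad
\Gamma'_e=\Gamma_e\,s^{\min(w_e(u),w_e(v))}\quad(e\neq S,N)~.
\]
Take $\Gamma$ so large that $V+\Gamma=V+\Gamma'=V_\infty$. Then $\dim(V\cap\Gamma')-\dim(V\cap\Gamma)$ is the relative dimension of $\Gamma'$ and $\Gamma$. This equals
\[
-\sum_eL_e\min\big(w_e(u),w_e(v)\big)-\dim\operatorname{coker}\big(v\text{ on }\Gamma_S/\Gamma_Ss\big)-\dim\operatorname{coker}\big(v'\text{ on }\Gamma_N/\Gamma_Ns\big)~.
\]
If the monomials of $u$ and $v$ occupy all four vertices of the unit square, the first term is $a+b$. Each missing vertex $(i,j)$ lowers it by at least $\nu_{ij}$. So the whole expression is at most $\beta$.

Put $Y=(V\cap\Gamma)v$. Then $Y+Y\tilde y\subseteq V\cap\Gamma'$, and so $\dim(Y+Y\tilde y)/Y\leq\beta$. The $K[\tilde y^{\pm1}]$-module generated by $Y$ therefore has rank at most $\beta$.

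Now keep $\Gamma_S$ and $\Gamma_N$ fixed and let the other $\Gamma_e$ exhaust $\widehat V_e$. The increasing union of the spaces $Y$ is stable under $x^{\pm1}$. It is nonzero, because $a>0$ implies $L_e>0$ for some $e\neq S,N$. Its span over $K[\tilde y^{\pm1}]$ is thus a nonzero submodule of $Q_\xi$ for the new coordinate system, of rank at most $\beta$. This submodule contains the smallest one, so $\tilde b\leq\beta$.
\end{proof}

We can now prove our first main result.

\begin{theo}\label{theo:q}
Let $k$ be algebraically closed and let $q\in k^\times$ not be a root of unity. The automorphism group of the skew field of the quantum plane is generated by the inner automorphisms and the maps \eqref{eqn:qgen}.
\end{theo}
\begin{proof}
Suppose that $\sigma\notin G$. Passing to $(y,x^{-1})$ exchanges $a$ and $b$. So by Lemma \ref{lem:end} both are positive in every coordinate system. Take any coordinate system in which $a+b$ is minimal. Lemma \ref{lem:reduce}, applied to $(x,y)$ and to $(y,x^{-1})$, gives
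\[
m_S+m_N\leq a~,\qquad m_W+m_E\leq b~.
\]
Place $\Pi$ in the rectangle $[0,b]\times[0,a]$. Choose any point
\[
o\in[m_W,b-m_E]\times[m_S,a-m_N]
\]
and put $h_e=e(o)-\min_\Pi e$. For the four sides we have $h_e\geq m_e\geq\mu_e$.

For slanted $e$ we claim that $h_e\geq L_e$, and hence again $h_e\geq\mu_e$. By symmetry let $e_1,e_2>0$, and put $\nu=\nu_{00}$. Follow the lower left boundary of $\Pi$ to the point $p$ at which the edges with normals $e'_1\geq e'_2$ end. Then $p_1$ is the sum of the horizontal extents $L_{e'}e'_2$ of these edges, and $p_2$ is the sum of the vertical extents $L_{e'}e'_1$ of the remaining ones. So $p_1+p_2=\nu$. Both coordinates of $o$ are at least $\nu$, and therefore
\[
h_e\geq e(o)-e(p)\geq(e_1+e_2)\,\nu-\max(e_1,e_2)\,\nu\geq\nu\geq L_e~.
\]

Proposition \ref{propo:noether} says that $\sum_eh_eL_e\leq\sum_e\mu_eL^0_e$. Since $h_e\geq\mu_e$ and $L_e\geq L_e^0$, equality holds term by term. Lemma \ref{lem:move} then forces $h_{e_+}=h_{e_-}=0$. As $L_{e_\pm}>0$, we conclude:
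\begin{equation}\label{eqn:notslanted}
\text{if $a+b$ is minimal, then neither $e_+$ nor $e_-$ is slanted.}
\end{equation}

The vectors $e_\pm$ are distinct, and they are not opposite because $a,b>0$. After relabelling, $e_+\in\{W,E\}$ and $e_-\in\{S,N\}$. Since $h_{e_-}=0$ for every allowed point $o$, the interval $[m_S,a-m_N]$ is $\{0\}$ or $\{a\}$. So one of $m_S,m_N$ is $0$ and the other is $a$.

Apply Lemma \ref{lem:reduce} with a polynomial of weight $a$ on the latter side, and with either $1$ or $x$ on the former. Both choices give $\tilde b\leq b$, so both new coordinate systems are minimal. The two values of $w_+(\tilde y)$ differ by $w_+(x)=\pm1$, so one of them is nonzero. In that system $e_+$ is slanted, which contradicts \eqref{eqn:notslanted}.
\end{proof}

Factorizing $f$ into linear factors, we see that the inner automorphisms, the monomial automorphisms and the single map $(x,y)\mapsto(x,(1+x)\,y)$ already generate the group.

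\section{\label{sec:weyl}The Weyl plane}
Let $A$ now be the Weyl algebra, and assume that $a>0$. The action of $-y$ makes $\MM$ into a connection of rank $a$ over $K(x)$. Because $\End(V)=K$, the modules $V_i$ are simple. So their connections $\MM_i$ over $\Omega(x)$ are irreducible, and $V_i$ is the minimal extension of $\MM_i$ to the affine line. By Lemma \ref{lem:V} b), changes of coordinate system realize the following operations on $\MM$: M\"obius transformations over $k$, tensor products with rank one connections over $k(x)$, and the Fourier transform.

Let $\Psi$ be a formal connection over $\Omega((u))$ with slopes $s_1,\dots,s_{\rk\Psi}$, and let $\Psi^\nabla$ be its space of horizontal sections. Put
\begin{equation}
\irr\Psi=\sum_is_i~,\qquad \delta(\Psi)=\irr\Psi+\rk\Psi-\dim\Psi^\nabla~,\qquad c(\Psi)=\sum_i\max(s_i-1,0)~.
\end{equation}
For a connection over $\Omega(x)$, a subscript $z\in\bbP^1(\Omega)$ refers to its formal type at $z$. We call $z$ singular if this formal type is nontrivial, that is, if $\delta_z>0$. We use the Levelt--Turrittin classification and the following known facts; see \cite{Del,Mal,BE} and \cite[Section 3]{Ari}.
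\begin{itemize}
\item[(F1)] Let $\HH$ be a connection without poles on $U=\bbP^1\setminus\Sigma$, where $\Sigma$ is finite and nonempty. Its de Rham cohomology satisfies
\[
\dim H^0(U,\HH)-\dim H^1(U,\HH)=(2-|\Sigma|)\rk\HH-\sum_{z\in\Sigma}\irr_z\HH~.
\]
For a formal connection, $H^0$ and $H^1$ have the same dimension.
\item[(F2)] A nontrivial irreducible connection of rank $a$ has $\sum_z\delta_z\geq2a$.
\item[(F3)] The Fourier transform of the minimal extension of an irreducible connection has rank $c_\infty+\sum_{z\neq\infty}\delta_z$.
\item[(F4)] Suppose that an irreducible connection of rank $a$ is, at $\infty$, a direct sum of copies of a regular rank one connection with exponent $\kappa\notin\bbZ$. Apply the Fourier transform, tensor with the Kummer connection of exponent $\pm\kappa$, take the minimal extension, and transform again. For a suitable sign, this middle convolution has rank $\sum_{z\neq\infty}\delta_z-a$.
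\end{itemize}

Let $\HH=\Hom_{\Omega(x)}(\MM_2,\MM_1)$.

\begin{propo}[Noether inequality]\label{propo:noetherW}
We have $\sum_z\delta_z(\HH)\leq2a^2$.
\end{propo}
\begin{proof}
Let $X$ be the tensor product of $\MM_1$ with the ad\`eles of $\Omega(x)$. The dual connection is the left module $E=\Omega(x)\otimes_{\Omega[x]}V_1^\vee$. By Serre duality, $\MM_1$ is discrete in $X$ and the residue pairing identifies $X/\MM_1$ with $E^*$. Lemma \ref{lem:tate} gives $X\simeq X_D$ for a derivation $D:A_\Omega\to E\otimes_\Omega\MM_1$.

By \eqref{eqn:pd} and \eqref{eqn:exttor}, the map $H^1(A_\Omega,V_1^\vee\otimes V_1)\to H^1(A_\Omega,E\otimes\MM_1)$ is the map $\End(V_1)\to\Hom(V_1,\MM_1)$. This is bijective, since $V_1$ is the only simple submodule of $\MM_1$. So we may assume that $D$ takes values in $V_1^\vee\otimes V_1$.

The obstruction cocycle of a map $V_2\to E^*$ then depends only on the induced map $V_2\to(V_1^\vee)^*$. It is a coboundary by Proposition \ref{propo:lift}. Hence $\Ext^1(V_2,\MM_1)\to\Ext^1(V_2,X)$ is injective. In other words, a rational $\HH$-valued form which has an ad\`elic primitive has a rational primitive.

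Take $U$ as in (F1). A form which is regular on $U$ has regular formal primitives at the points of $U$, and any rational primitive of it is regular on $U$. So $H^1(U,\HH)$ embeds in $\bigoplus_{z\in\Sigma}H^1(\HH_z)$. The inequality now follows from (F1).
\end{proof}

We must lower $a$ by operations defined over $k$, so we distinguish constant local data from data depending on $\lambda$. Let $W$ be an irreducible formal connection at a point of $\bbP^1(k)$. Call $W$ \emph{constant} if it is defined over $k$. Call it \emph{moving} if it is neither constant nor the tensor product of a constant rank one connection with a regular rank one connection.

\begin{lem}\label{lem:moveW}
Either $\MM$ has a singular point outside $\bbP^1(k)$, or its formal type over $\overline K$ at some point of $\bbP^1(k)$ has a moving composition factor.
\end{lem}
\begin{proof}
Let $w$ be the valuation of $\widehat F=k(\xi)((\eta^{-1}))$. It is trivial on $k(\xi)$, and
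\begin{equation}\label{eqn:comm}
w(fg-gf)>w(f)+w(g)\qquad\text{for }f,g\neq0~.
\end{equation}

Suppose first that $w$ is trivial on $k(x)$. The residue of $x$ is then some $z\in K\setminus k$, and $w(y)<0$ by \eqref{eqn:comm}. If $z$ were not singular, the localization of $V$ at $x=z$ would be generated by finitely many $g_i\in V$ over the local ring. For each $g\in V$ we could then find $p\in K[x]$ with $p(z)\neq0$ and $gp\in\sum_ig_iK[x]$. As $w(gp)=w(g)$, the valuation would be bounded below on $V$. This contradicts $w(y)<0$, so $z$ is singular.

Otherwise $w(u)>0$ for a local coordinate $u\in k(x)$ at some $z\in\bbP^1(k)$. Then $\widehat F$ is a $K((u))$-vector space, with $K$ acting on the left and $u$ on the right. The formal type $\MM_z$ has a nonzero image $Y$ in $\widehat F$. Let $W$ be an irreducible subconnection of $Y$ over $\overline K$. We show that $W$ is moving, using that solution spaces commute with extension of constants.

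If $W$ is constant, some nonzero element of $Y$ is killed by a nonzero differential operator over $k((u))$. The ring of these operators is simple, so it embeds in the division ring $\widehat F$. This is a contradiction.

If $W$ is a constant rank one connection times a regular one, some nonzero $g\in Y$ is killed by $p(\vartheta)$. Here $p$ is a nonzero polynomial over $K$, and $\vartheta\in F$ is a twisted Euler operator with $\vartheta u-u\vartheta=u$. By \eqref{eqn:comm} we have $w(\vartheta)<0$. So the top term of $g\,p(\vartheta)$ cannot cancel, which is again a contradiction.
\end{proof}

Let $\Psi$ be the formal type of $\MM_1$ at $z$, and let $W$ be a composition factor of the formal type of $\MM_2$ at $z$. Following \cite{Ari}, we consider
\begin{equation}
d(W):=\delta\big(\Hom_{\Omega((u))}(W,\Psi)\big)/\rk W~.
\end{equation}

\begin{lem}\label{lem:local}
Let $z\in\bbP^1(k)$. There is a constant formal connection $\ell$ of rank one for which one of the following holds.
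\begin{itemize}
\item[(I)] $W\simeq\ell$, so that $d(W)=\delta(\ell^{-1}\otimes\Psi)$.
\item[(II)] $d(W)\geq a+\min\big(a,\,c(\ell^{-1}\otimes\Psi)\big)$, and the inequality is strict if $W$ is moving.
\end{itemize}
\end{lem}
\begin{proof}
The formal invariants of $\Psi$ and of $W$ are algebraic over $k(\lambda_1)$ and $k(\lambda_2)$, respectively. So $W$ can be isomorphic to a composition factor of $\Psi$ only if it is constant.

Read an exponential factor $\theta$ of $W$ from its most polar term onwards. Take the longest initial part with integral exponents and coefficients in $k$. Let $\ell$ be the corresponding rank one connection, and twist both $W$ and $\Psi$ by $\ell^{-1}$. If now $\theta=0$, then $W$ is regular of rank one. If it is constant, we absorb it into $\ell$ and obtain (I). If not, then $d(W)=a+\irr\Psi$ and $W$ is not moving, which gives (II).

Suppose that $\theta$ has leading term $\gamma u^{-\rho}$ with $\rho>0$. For a composition factor $W'$ of $\Psi$, of slope $s$, put
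\[
\varepsilon(W')=\frac{\irr\Hom(W,W')-\dim\Hom(W,W')^\nabla}{\rk W\ \rk W'}~.
\]
Then $d(W)\geq a+\sum_{W'}\rk W'\ \varepsilon(W')$. If $s\neq\rho$ or $\gamma\notin k$, no leading terms cancel and $\varepsilon(W')=\max(s,\rho)$. This number exceeds $\max(s-1,0)$, which settles the case $\gamma\notin k$. It also exceeds $1$ when $\rho>2$.

If $\gamma\in k$, then $\rho=p/r$ in lowest terms with $r\geq2$. Let $s=\rho$. Then $r$ divides both ranks, and at most a fraction $1/r$ of the pairs of exponential factors have equal leading terms. Hence
\[
\varepsilon(W')\geq\rho\Big(1-\frac1r\Big)-\frac1{r^2}=\frac{p(r-1)-1}{r^2}~,
\]
strictly so if $W$ is not constant. If $\rho<2$, then $p+1\leq2r\leq r^2$, and the right-hand side is at least $\max(\rho-1,0)$. If $\rho>2$, then $p\geq2r+1$, and it is at least $1$. Summing over $W'$ gives (II) in both cases.
\end{proof}

\begin{theo}\label{theo:weyl}
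Let $k$ be algebraically closed of characteristic zero. The automorphism group of the first Weyl skew field is generated by the inner automorphisms and the maps \eqref{eqn:wgen}.
\end{theo}
\begin{proof}
Choose a coordinate system in which $a$ is minimal. By Lemma \ref{lem:end} it suffices to exclude $a>0$.

Let $Z$ consist of $\bbP^1(k)$ and the singular points of $\MM_1$. For $z\in Z$ choose a composition factor $W_z$ of $(\MM_2)_z$ for which $d_z:=d(W_z)$ is least. If $z\in Z\setminus\bbP^1(k)$, then $z$ is not singular for $\MM_2$, so (I) holds with $\ell$ trivial. Rank and irregularity are additive, while the dimension of the horizontal sections is subadditive. Therefore $\delta_z(\HH)\geq a\,d_z$, with equality only if all composition factors have the same value of $d$. Proposition \ref{propo:noetherW} gives
\begin{equation}\label{eqn:sumd}
\sum_{z\in Z}d_z\leq2a~.
\end{equation}
If equality holds, then $\MM_2$ has no singular point outside $\bbP^1(k)$, since such a point lies outside $Z$ and has $\delta_z(\HH)>0$. In that case Lemma \ref{lem:moveW} allows us to choose some $W_z$ to be moving. So we may assume that \eqref{eqn:sumd} is strict or that some $W_z$ is moving.

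Suppose that (II) occurs at some point. Take a point with moving $W_z$ if there is one, and send it to $\infty$ by a M\"obius transformation. With $c=c(\ell^{-1}\otimes\Psi)$ at this point, we obtain
\[
a+\min(a,c)+\sum_{z\neq\infty}d_z<2a~.
\]
So $c<a$, and every other point has $d_z<a$ and satisfies (I). There is a rank one connection over $k(x)$ which has the chosen formal type $\ell$ at every finite point and the chosen exponential factor at $\infty$. Twist by its inverse. By (F3), the Fourier transform then has rank $c+\sum_{z\neq\infty}d_z<a$, contrary to minimality.

Suppose finally that (I) holds everywhere. Then \eqref{eqn:sumd} is strict. Send to $\infty$ a point of $\bbP^1(k)$ which is singular for neither $\MM_i$, and twist as before. Now $\sum_{z\neq\infty}\delta_z<2a$, and the formal type at $\infty$ is a sum of copies of a regular rank one connection with exponent $\kappa\in k$. If $\kappa\in\bbZ$, the connection is trivial by (F2). Then $y$ kills a nonzero element of $V\subset F$, which is absurd. If $\kappa\notin\bbZ$, then (F4) produces a coordinate system of rank less than $a$, again contrary to minimality.
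\end{proof}

\section{\label{sec:higher}Mapping spaces in higher dimensions}
In this section $k$ is any field. Let $M\simeq\bbZ^n$ with $n\geq2$, and let $q:M\times M\to k^\times$ be an alternating bicharacter. The quantum torus $A$ has a basis $x^m$, $m\in M$, with $x^mx^{m'}\in k^\times x^{m+m'}$ and $x^mx^{m'}=q(m,m')\,x^{m'}x^m$. Let $F$ be its skew field of fractions.

Let $A'$ be a second quantum torus, with lattice $M'$ of rank $n'$, bicharacter $q'$ and basis $z^m$. We study the points of $A'$ at the stage $F$, that is, the algebra maps $\sigma:A'\to F$. Such a point is \emph{monomial} if every $\sigma(z^m)$ is a scalar multiple of a monomial. We first show that every point has a graph of the expected dimension.

\begin{propo}\label{propo:graph}
There is a nonzero $g\in F$ such that the $A'\otimes A^{\mathrm{op}}$-module $N=\sigma(A')\,g\,A$ has Gelfand--Kirillov dimension at most $n$.
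\end{propo}
\begin{proof}
Let $T\subset A'\otimes A^{\mathrm{op}}$ be the skew polynomial ring on the $n'+n$ generators. It is Auslander regular and Cohen--Macaulay \cite{LS}. In particular, for every finitely generated $T$-module $Y$,
\begin{equation}\label{eqn:aus}
\operatorname{GKdim}\Ext^j_T(Y,T)\leq n'+n-j~.
\end{equation}
The ring $B=A'\otimes F^{\mathrm{op}}$ is an Ore localization of $T$. For the generators $z_i$ of $A'$, the elements $u_i=z_i\otimes\sigma(z_i)^{-1}$ commute. Moreover, $B$ is free on both sides over $k[u_1^{\pm1},\dots,u_{n'}^{\pm1}]$. The Koszul complex therefore gives
\[
\Ext^{n'}_B\Big(B\big/\textstyle\sum_i(u_i-1)B,\ B\Big)\simeq B\big/\sum_iB(u_i-1)\simeq F~,
\]
where $a'\otimes f'$ acts on $F$ by $f\mapsto\sigma(a')ff'$.

Let $Y$ be the $T$-submodule of $B/\sum_i(u_i-1)B$ generated by $1$. Since $\Ext$ commutes with localization, $\Ext^{n'}_T(Y,T)$ localizes to $F$. Let $g\neq0$ lie in its image. By \eqref{eqn:aus}, $Tg$ has dimension at most $n$. The same holds for $N$, because one monomial carries all Laurent monomials of degree at most $r$ into polynomials of degree $O(r)$.
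\end{proof}

For $f=P_1P_2^{-1}\in F^\times$ and $\chi\in\Hom(M,\mathbb R)$, let $h_f(\chi)$ be the minimum of $\chi$ on the exponents of $P_1$ minus its minimum on those of $P_2$. For fixed $\chi$ this is a valuation. For fixed $f$ it is a continuous function which is linear on the cones of a rational fan. If $\chi$ is injective, then $h_f(\chi)=\chi(v_\chi f)$ for the leading exponent $v_\chi f\in M$.

Call $\chi$ a \emph{wall point} if its kernel is $\bbZ t$ with $t\neq0$. The initial form of $f$ at a wall point is
\[
\ini_\chi f=r(X)\,x^m~,\qquad X=x^t~,\quad r\in k(X)~.
\]
Let $\operatorname{div}_\chi f$ be the divisor of $r$ on $\overline k{}^\times$. As we cross from $\chi(t)>0$ to $\chi(t)<0$, the leading exponent changes by $(\deg\operatorname{div}_\chi f)\,t$. So $h_f$ is concave if this degree is nonnegative at all wall points.

For injective $\chi$, the map $\phi_\chi(m)=v_\chi\,\sigma(z^m)$ is a homomorphism $M'\to M$. Comparing leading terms gives $q(\phi_\chi m,\phi_\chi m')=q'(m,m')$.

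\begin{theo}\label{theo:higher}
Let $\phi=\phi_{\chi_0}$ for one injective $\chi_0$. Suppose that the group $q(\phi M',t)\subset k^\times$ has rank at least two for every nonzero $t\in M$. Then $\sigma$ is conjugate by an element of $F^\times$ to a monomial map.
\end{theo}
\begin{proof}
We first study the initial forms of $\sigma$. Choose a rational fan which refines the normal fans of numerators and denominators of the $\sigma(z_i)$. Let $\chi$ be a wall point such that $\phi_{\chi'}=\phi$ for nearby injective $\chi'$ on one side. Put
\[
\gamma_m=q(\phi m,t)~,\qquad D_m=\operatorname{div}_\chi\sigma(z^m)~,
\]
and let $\gamma\in k^\times$ act on divisors through $r(X)\mapsto r(\gamma X)$. Then $D_{m+m'}=D_m+\gamma_mD_{m'}$, and so
\begin{equation}\label{eqn:cocycle}
(1-\gamma_{m'})\,D_m=(1-\gamma_m)\,D_{m'}~.
\end{equation}
Choose $m_1,m_2$ such that $\gamma_1=\gamma_{m_1}$ and $\gamma_2=\gamma_{m_2}$ are multiplicatively independent. The divisors form a free module over $\bbZ[\gamma_1^{\pm1},\gamma_2^{\pm1}]$, and in this factorial ring $1-\gamma_1$ and $1-\gamma_2$ are coprime. By \eqref{eqn:cocycle}, we have $D_{m_1}=(1-\gamma_1)\Delta_\chi$ for a unique divisor $\Delta_\chi$. Using \eqref{eqn:cocycle} again,
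\begin{equation}\label{eqn:cob}
D_m=(1-\gamma_m)\,\Delta_\chi\qquad\text{for all }m\in M'~.
\end{equation}
In particular $\deg D_m=0$, so the leading exponents do not change across the wall. Passing from chamber to chamber, we find that $\phi_\chi=\phi$ for every injective $\chi$, and that \eqref{eqn:cob} holds at every wall point. The divisor $\Delta_\chi$ is constant along each wall of the fan and vanishes off these walls.

Next let $N$ and $g$ be as in Proposition \ref{propo:graph}. We claim that
\begin{equation}\label{eqn:nopoles}
\operatorname{div}_\chi f\geq\Delta_\chi\qquad\text{for all }0\neq f\in N\text{ and all wall points }\chi~.
\end{equation}
Choose $\rho\in\overline k(X)$ with divisor $\Delta_\chi$, and write $\ini_\chi f=\rho(X)\,r(X)\,x^{m_0}$. By \eqref{eqn:cob}, the initial form of $\sigma(z^{im_1+jm_2})\,f\,x^m$ is $\rho(X)\,r(\gamma_1^i\gamma_2^jX)$ times a scalar multiple of a monomial.

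Suppose that $r$ has a pole in $\overline k{}^\times$. Then its translates $r(\gamma_1^i\gamma_2^jX)$ are linearly independent, even after multiplying each by a power of $X$. Indeed, in a nontrivial linear combination, the lexicographically last pole on the orbit of that pole occurs in only one term. Let $|i|,|j|\leq l$, and choose $m$ so that the exponent of the monomial runs through a box of radius $l$ in $M/\bbZ t$. We obtain at least $l^2\,l^{n-1}$ linearly independent elements from $f$ by applying monomials of degree $O(l)$. This contradicts Proposition \ref{propo:graph} and proves \eqref{eqn:nopoles}.

Let $P$ be a product of sufficiently high powers of $1+x^t$, where $t$ runs through the primitive normals of the walls of the fan. By \eqref{eqn:nopoles}, $h_{fP}$ is concave for every nonzero $f\in N$. Consider the vector space
\[
Y=\{f\in N\setminus 0: h_f\geq h_g\}\cup\{0\}~.
\]
Since $h_{\sigma(z^m)}=h_{x^{\phi m}}$, it is stable under the operators $f\mapsto\sigma(z^m)\,f\,(x^{\phi m})^{-1}$, and these operators preserve $v_{\chi_0}$. For nonzero $f\in Y$, concavity gives
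\[
\chi\big(v_{\chi_0}(fP)\big)\geq h_{fP}(\chi)\geq h_{gP}(\chi)\qquad\text{for all }\chi~.
\]
So $v_{\chi_0}$ takes only finitely many values on $Y\setminus0$. The elements on which $\chi_0\circ v_{\chi_0}$ is largest form, with $0$, a line $kg_0$ which is stable under our operators. Hence $g_0^{-1}\sigma(z^m)\,g_0\in k^\times x^{\phi m}$ for all $m$.
\end{proof}

For automorphisms the hypothesis is sharp. Let $\Aut(M,q)$ be the group of automorphisms of $M$ which preserve $q$.

\begin{cor}\label{cor:rigid}
The following are equivalent.
\begin{itemize}
\item[(i)] The group $q(M,t)$ has rank at least two for every nonzero $t\in M$.
\item[(ii)] Every automorphism of $F$ is the composite of a monomial and an inner automorphism.
\end{itemize}
If they hold, then every endomorphism of $F$ is conjugate to a monomial one, and there is an exact sequence
\begin{equation}
1\longrightarrow\Hom(M,k^\times)/M\longrightarrow\Out(F)\longrightarrow\Aut(M,q)\longrightarrow1~,
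\end{equation}
where $M$ is embedded by $m\mapsto q(m,-)$.
\end{cor}
\begin{proof}
Assume (i), and let $\sigma$ be an endomorphism. The kernel of $\phi$ pairs trivially with $M$, so it is zero. Thus $\phi M$ has finite index and Theorem \ref{theo:higher} applies. A monomial endomorphism is surjective exactly when $\phi$ is, and every element of $\Aut(M,q)$ is induced by a monomial automorphism. If conjugation by $g$ is monomial, its leading terms show that it agrees with conjugation by $x^{v_{\chi_0}g}$. This proves (ii) and the remaining assertions.

Suppose that (i) fails for $t$. After replacing $t$ by a multiple, $q(M,t)$ is trivial or infinite cyclic. We can then choose generators $x_1,\dots,x_n$ of $A$ such that $x^t$ is a monomial in $x_1,\dots,x_{n-1}$ and commutes with each of them. Fixing these and sending $x_n$ to $(1+x^t)\,x_n$ defines an automorphism of $F$. Its map $\phi_\chi$ depends on $\chi$, whereas that of a composite as in (ii) does not.
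\end{proof}

\begin{cor}[Artamonov's conjecture]\label{cor:art}
Let $n\geq3$, and let the $q_{ij}$ with $i<j$ be multiplicatively independent. Every $k$-algebra endomorphism of $F$ is an automorphism of the form
\begin{equation}
x_i\longmapsto c_i\,g\,x_i^{\epsilon}\,g^{-1}\qquad(i=1,\dots,n)~,
\end{equation}
with $c_i\in k^\times$, $g\in F^\times$ and $\epsilon=\pm1$.
\end{cor}
\begin{proof}
The map $q:\bigwedge^2M\to k^\times$ is injective, so $q(M,t)$ has rank $n-1\geq2$ and Corollary \ref{cor:rigid} applies. Moreover $\bigwedge^2\phi$ is the identity. Hence $\phi$ preserves every rational plane and, as $n\geq3$, every rational line. It follows that $\phi=\pm1$.
\end{proof}

\appendix
\section{\label{app}Technical details for Section \ref{sec:q}}
We prove Proposition \ref{propo:inf}. To shorten the notation we write $A$ for $A_{K'}$.

\subsection{Lattices}
The ring $\widehat A_e$ arises from the noetherian ring $K'[t^{\pm1}][s]$ by completing at the normal element $s$ and inverting it. By the Artin--Rees lemma it is flat over $A$ on both sides.

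Let $U=A/PA$ with $P\neq0$, and let $\Pi$ be the Newton polygon of $P$. The graded module of $\widehat U_e$ for the filtration by $w_e$ is $A/\ini_e(P)A$. So $L_e(U)$ is the lattice length of the face of $\Pi$ with inner normal $e$, and the steps of this filtration are lattices. A general $U$ is a quotient of a finite sum of such cyclic modules. This gives the first sentence of the proposition.

For c), choose an eigenvalue $c$ of $t$ on $\Gamma_e/\Gamma_es$ which differs from $q^jc'$ for all eigenvalues $c'$ and all $j>0$. Then $t-c$ is bijective on $\Gamma_es$, so an eigenvector lifts to $\Gamma_e$. It spans a submodule $\widehat A_e/(t-c)\widehat A_e$, and we conclude by induction on $L_e$.

\subsection{Discreteness and cocompactness}
We show that $U\to U_\infty/\Gamma$ has finite-dimensional kernel and cokernel. This does not depend on $\Gamma$. It implies a), because the kernel of $U\to U_\infty$ is then a finite-dimensional $A$-module and so vanishes.

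Let $U=A/PA$. If $\Pi$ is a point, then $U=0$. If $\Pi$ is a segment, we may take $P\in K'[t]$, and the claim is clear from $U=\bigoplus_j\big(K'[t^{\pm1}]/(P)\big)s^j$.

Otherwise fix an interior point $o$ of $\Pi$ and put $\Pi_r=\Pi+r(\Pi-o)$ for real $r\geq0$. Let $U_r\subset U$ be spanned by the monomials in $\Pi_r$. Let $\Gamma_r$ be the lattice whose components are the images of $\{w_e\geq\min_{\Pi_r}e\}$. These filtrations are exhaustive and jump at a discrete set of values. It suffices to show that
\[
U_r/U_{<r}\longrightarrow\Gamma_r/\Gamma_{<r}
\]
is bijective for large $r$.

A component $e$ of the target is either zero or spanned by any $L_e$ consecutive monomials on the line containing the corresponding edge of $\Pi_r$. For large $r$ these can be taken in the interior of that edge, and they then vanish in the other components. This proves surjectivity.

Let $f$ be supported in $\Pi_r$ and map into $\Gamma_{<r}$. The part of $f$ on an edge $e$ equals $\ini_e(P)\,g$, where $g$ is supported on the corresponding edge of $r(\Pi-o)$. Then $f-Pg$ is supported in $\Pi_r$ and has no terms on that edge. It has none on the edges cleared earlier either, because $g$ involves a vertex only if $f$ does. Clearing the edges in turn proves injectivity.

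In general, write $U=C/U'$ with $C$ a finite sum of modules $A/PA$. Finiteness of the cokernel passes from $C$ to $U$, so it holds for all modules, including $U'$. Let $\Gamma$ be the image of a lattice $\Gamma_C$. Then $\Gamma_C+U'_\infty\subseteq\Gamma'_C+U'$ for a larger lattice $\Gamma'_C$. So the kernel of $U\to U_\infty/\Gamma$ lies in the image of the finite-dimensional space $C\cap\Gamma'_C$.

\subsection{The Euler form}
Let $0\neq P\in A$ and $\Gamma'=\bigoplus_e\Gamma_es^{w_e(P)}$. Right multiplication by $P$ induces a filtered map $U_\infty/\Gamma\to U_\infty/\Gamma'$. Up to powers of $s$, its graded pieces are the operators $p_e(q^jt)$ on $\Gamma_e/\Gamma_es$, where $\ini_e(P)=p_e(t)\,s^{w_e(P)}$. Almost all of them are bijective, so the map is Fredholm of index zero. Comparing with the Fredholm maps from $U$ to its source and target, we find that $P$ is Fredholm on $U$ and that
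\begin{equation}\label{eqn:index}
\dim\Ext^1(A/PA,U)-\dim\Hom(A/PA,U)=-\sum_eL_e(U)\,w_e(P)~.
\end{equation}
Taking for $P$ a monomial gives $\sum_eL_e(U)\,e=0$. The long exact sequence of a presentation $C/U'$ shows that $\Hom$ and $\Ext^1$ are finite-dimensional for all finitely generated torsion modules.

Finitely generated projective $A$-modules are stably free \cite[Chapter 12]{MR}. By the localization sequence, $K_1$ of the skew field of fractions of $A$ therefore maps onto the Grothendieck group of torsion modules. So
\[
[U]=[A/P_1A]-[A/P_2A]
\]
for some nonzero $P_1,P_2\in A$. Since the $L_e$ are additive, the Newton polygon of $P_1$ is, up to translation, the Minkowski sum of $\Pi(U)$ and that of $P_2$. Formula \eqref{eqn:euler} now follows from \eqref{eqn:index}. The statement on ranks is clear for $A/PA$ and follows by additivity as well. This proves b).

\subsection{Duality}
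Let $K'$ be algebraically closed and let $\mathbb F$ be the skew field of fractions of $A$. It embeds in $\widehat{\mathbb F}_e=K'(t)((s))$. For $f\in\widehat{\mathbb F}_e$, expand the coefficient of $s^0$ at $t=0$ and at $t=\infty$. Let $\operatorname{res}_ef$ be the first constant term minus the second. This functional vanishes on $\widehat A_e$ and satisfies $\operatorname{res}_e(fP)=\operatorname{res}_e(Pf)$ for $P\in A$. Moreover,
\begin{equation}\label{eqn:res}
\sum_e\operatorname{res}_ef=0\qquad\text{for }f\in\mathbb F~.
\end{equation}
To see this, write $f=P^{-1}P'$. Each vertex of the Newton polygon of $P$ gives a geometric series expansion of $f$. If $e$ is normal to an edge, then $\operatorname{res}_ef$ is the difference of the constant terms of the expansions at its two ends. Otherwise it is zero. The condition $st=qts$ orients the edges consistently, so the sum telescopes.

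We have $U^\vee=\Hom(U,\mathbb F/A)$ and, by flatness, $\widehat A_e\otimes_AU^\vee=\Hom(\widehat U_e,\widehat{\mathbb F}_e/\widehat A_e)$. Evaluation followed by $\operatorname{res}_e$ pairs the latter module with $\widehat U_e$. For the module $\widehat A_e/(t-c)\widehat A_e$ this is a perfect topological pairing, because $\operatorname{res}_e\big((t-c)^{-1}\big)=-c^{-1}\neq0$. By c) and exactness it is perfect in general.

Summing over $e$ gives an $A$-balanced perfect pairing of $U_\infty$ with $(U^\vee)_\infty$. By the version of a) for left modules, $U^\vee$ is discrete and cocompact in $(U^\vee)_\infty$. Its annihilator $U''\subset U_\infty$ is therefore discrete, and $U_\infty/U''\simeq(U^\vee)^*$. By \eqref{eqn:res}, $U''$ contains the cocompact submodule $U$. So $U''/U$ is a finite-dimensional $A$-module and hence vanishes. This proves d).

\end{document}
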